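\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SO}{SO}

\newtheorem{theorem}{Theorem}[section]
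\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Ramsey Sets of Rational Spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a non-degenerate isotropic quadratic form over the rationals, such as the Minkowski form in any dimension, we determine which finite configurations have a monochromatic isometric copy in every finite colouring of the underlying space. They are exactly the configurations which lie on a sphere of the form, and these have copies in every set of positive upper Banach density. Thus the answer that Graham conjectured for Euclidean Ramsey sets is correct in rational spacetime, with no increase in dimension. As an application, we show that every rational spherical configuration in Euclidean $n$-space occurs in all dense subsets of $\bF_p^{n+2}$ when $p$ is large. The proof combines a counting argument, which replaces van der Corput differencing, with a rigidity theorem for measures on adelic nilmanifolds.
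\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ramsey sets and spheres}

A finite Euclidean configuration is called Ramsey if, for every number of colours, each colouring of a Euclidean space of large enough dimension contains a monochromatic congruent copy of it. The problem of classifying these configurations goes back to Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{EGMRSS}, who proved that they all lie on spheres. Graham \cite{Gr2} conjectured the converse. A counterexample was recently given by P\'alv\"olgyi \cite{Pal}; see also \cite{OAI}.

In the Euclidean problem the dimension has to grow with the number of colours, because spheres are bounded. For an indefinite form this obstacle disappears, and one can ask for the Ramsey sets of a single space. Kosheleva and Kreinovich \cite{KK} raised this question for pairs of points. Davies \cite{Dav} answered it by showing that the rational Minkowski plane has infinite chromatic number, and Bj\"orklund and Fish \cite{BF} proved the density version of his theorem.

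Two classical results also fit into this picture if we write the Minkowski form as $Q(u,w)=uw$. Van der Waerden's theorem says that finite subsets of a light ray are Ramsey. Graham's theorem on right triangles of prescribed area \cite{Gr1} says the same about $\{(0,0),(1,0),(0,1)\}$. In higher dimensions, Bj\"orklund and Bulinski \cite{BB} found patterns in dense sets in which the distances to one common point are prescribed. We are not aware of an earlier treatment of general configurations, in which all mutual positions are prescribed.

\subsection{The classification}

In this paper we solve the classification problem over $\bQ$ in every dimension. Let $V$ be a $\bQ$-vector space of finite dimension $d\geq 2$, and let $Q$ be a non-degenerate quadratic form on $V$ which is \textbf{isotropic}, meaning that it vanishes at some non-zero vector. A \textbf{copy} of a finite set $F\subset V$ is a set $a+gF$, with $a\in V$ and $g\in \mathrm{O}(Q)$. We call $F$ \textbf{spherical} if
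\[
F\subset\{v\in V \mid Q(v-v_o)=c\}\quad\text{for some $v_o\in V$ and $c\in\bQ$}.
\]
The value $c=0$ is allowed, so light cones count as spheres. The \textbf{upper Banach density} of a subset of a countable abelian group is the supremum of its upper densities along F\o lner sequences.

\begin{theorem}\label{Thm_main}
For a non-empty finite set $F\subset V$, the following are equivalent:
\begin{itemize}
\item[$(i)$] Every finite colouring of $V$ contains a monochromatic copy of $F$.
\item[$(ii)$] Every subset of $V$ with positive upper Banach density contains a copy of $F$.
\item[$(iii)$] $F$ is spherical.
\end{itemize}
\end{theorem}

\begin{remark}
It is clear that $(ii)$ implies $(i)$. The content of the theorem is that $(iii)$ implies $(ii)$. This is proved in Section \ref{Sec:Main}, except for light cones in the plane, which are treated in Section \ref{Sec:Cones}.
\end{remark}

The remaining implication follows by the argument of \cite{EGMRSS}.

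\begin{proof}[Proof that $(i)$ implies $(iii)$]
Suppose that $F=\{v_1,\dots,v_k\}$ is not spherical. Completing the square, we see that $Q$ does not agree on $F$ with any affine function. Hence there are $\lambda_i\in\bQ$ such that
\[
\sum_i\lambda_i=0,\qquad \sum_i\lambda_iv_i=0,\qquad \sum_i\lambda_iQ(v_i)=1.
\]
Every copy $\{v_i'\}$ satisfies the same relations. Cut $\bR/\bZ$ into $2k$ equal half-open arcs, and colour $v$ by the list of arcs containing the numbers $\lambda_iQ(v)/2$. For a monochromatic copy, the number $\frac12=\sum_i\lambda_i(Q(v_i')-Q(v_1'))/2$ would be at distance less than $\frac12$ from $\bZ$, which is absurd.
\end{proof}

\begin{remark}[Isotropy is necessary]
An anisotropic form stays anisotropic over some completion of $\bQ$, where its spheres are compact. Tiling the completion of $V$ by small cells and colouring the cells greedily, we see that no set with two or more points satisfies $(i)$.
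\end{remark}

\begin{remark}[The theorem fails over $\bR$]
Let $Q(u,w)=uw$ on $\bR^2$, and let $v_i=(\tau_i,1/\tau_i)$, where $\tau_1,\dots,\tau_4$ are algebraically independent. Choose $\lambda\in\bR^4\setminus\{0\}$ with $\sum_i\lambda_i\tau_i^j=0$ for $j=0,\pm1$, and then a derivation $D$ of $\bR$ with
\[
\sum_i\lambda_iD(1/\tau_i)=0\quad\text{and}\quad\sum_i\lambda_i\tau_iD(1/\tau_i)=1.
\]
The function $B(u,w)=uD(w)$ satisfies $\sum_i\lambda_iB(a+t\tau_i,\,b+1/(t\tau_i))=1$ for all $a,b\in\bR$ and $t\neq0$. The colouring above, with $B(u,w)$ and $B(w,u)$ in place of $Q$, therefore has no monochromatic copy of this spherical set.
\end{remark}

\subsection{Dense sets in lattices and finite fields}

By compactness, finitely many rotations suffice for each density.

\begin{corollary}\label{Cor_uniform}
Let $F\subset V$ be spherical and let $\delta>0$. There is a finite set $\Theta\subset\mathrm{O}(Q)$ with the following property. If a subgroup $\Lambda\leq V$ contains $gF$ for all $g\in\Theta$, and $E\subset\Lambda$ has upper Banach density at least $\delta$ in $\Lambda$, then $E$ contains a translate of $gF$ for some $g\in\Theta$.
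\end{corollary}

\begin{proof}
Adding a set of coset representatives of $\Lambda$ to $E$, we may assume that $\Lambda=V$. Suppose that the statement fails along finite sets $\Theta_n$ which increase to $\mathrm{O}(Q)$. Furstenberg's correspondence principle gives translation-invariant random subsets of $V$ which contain $0$ with probability at least $\delta$ and contain no translate of $gF$ for $g\in\Theta_n$. A weak limit of these contains no copy of $F$. By the ergodic theorem it has positive upper Banach density with positive probability, which contradicts Theorem \ref{Thm_main}.
\end{proof}

Lyall, Magyar and Parshall \cite{LMP} studied Graham's conjecture over finite fields. They proved it for spherical configurations of $n+2$ points spanning $n$ dimensions, in ambient dimension at least $2n+6$. For a fixed configuration defined over $\bQ$, we can remove the restriction on the number of points and lower the dimension.

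\begin{corollary}
Let $F\subset\bQ^n$ be a finite subset of a Euclidean sphere, and let $\delta>0$. If $p$ is a sufficiently large prime, then every $E\subset\bF_p^{n+2}$ with $|E|\geq\delta p^{n+2}$ contains the image of $F \bmod p$ under an affine embedding $\bF_p^n\to\bF_p^{n+2}$ which is isometric for the dot products.
\end{corollary}

\begin{proof}
The centre of the sphere solves a rational linear system, so we may take it to be rational. Then $F\times\{0\}$ is spherical for $Q=x_1^2+\dots+x_n^2-x_{n+1}^2$. Let $\Theta$ be as in Corollary \ref{Cor_uniform}, and let $p$ be prime to all denominators in $F$ and $\Theta$. As $-1$ is a sum of two squares modulo $p$, the reduction of $Q$ embeds isometrically in $\bF_p^{n+2}$. The set $E$ has density at least $\delta$ in some coset of the image. Pull this part of $E$ back to $\Lambda=\bZ_{(p)}^{n+1}$ and apply Corollary \ref{Cor_uniform}.
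\end{proof}

\subsection{Outline of the proof}

By the theorem of Furstenberg and Katznelson \cite{FK}, a dense set contains a translate of some dilate $rF$. We show that, for spherical $F$, a suitably averaged count of copies of $rF$ hardly depends on $r$. There are two main steps.

The first step is to control this count by the seminorms of Host and Kra. In the plane, rotated copies are parametrized by $t$ and $1/t$, and van der Corput differencing does not simplify such expressions. We use instead the fact that a grid of high dimension has many more lines than points (Lemma \ref{Lemma_count}).

The second step concerns the structured part, which the inverse theorem of Green, Tao and Ziegler \cite{GTZ} turns into a random polynomial map from $V$ to a nilmanifold. We show that its law can be taken to be a mixture of homogeneous measures. In the plane, the abelian case of this statement rests on a measure classification from \cite{BF}. A calculation with spherical harmonics then shows that these measures do not detect the radius of a sphere.

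\section{Preliminaries}

\subsection{Groups of isometries}\label{subsec:groups}

Write $Q(v)=\langle v,v\rangle$. Choose null vectors $e_+,e_-$ with $2\langle e_+,e_-\rangle=1$, and let $V_0$ be their orthogonal complement. For $t\in\bQ^*$, the \textbf{boost} $\beta_t$ multiplies $e_\pm$ by $t^{\pm1}$ and fixes $V_0$. For $a\in V_0$, define the unipotent isometry $n_a$ by
\[
n_ae_+=e_+,\qquad n_ae_-=e_-+a-Q(a)e_+,\qquad n_ay=y-2\langle y,a\rangle e_+\quad(y\in V_0).
\]
Let $A=\{\beta_t\}$ and $N=\{n_a\}$, and define $N^-$ by exchanging $e_+$ and $e_-$. We set
\[
P=NA,\qquad G^+=\langle N,N^-\rangle,\qquad G=G^+A,\qquad H=V\rtimes P,\qquad \tG=V\rtimes G.
\]
If $d=2$, then $G=A$ and $\tG=H$. The group $G$ is Zariski dense in $\SO(Q)$, and so is $G^+$ if $d\geq3$. The group $H$ is solvable, hence amenable, and it is generated by the conjugates of $A$. Its subgroup $H_u=V\rtimes N$ has no proper subgroup of finite index.

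In an algebraic representation of $\SO(Q)$, a vector fixed by $P$ is fixed by $G$. Indeed, for anisotropic $a\in V_0$ it is a highest weight vector of weight zero for the orthogonal group of the span of $e_+,a,e_-$. Such $a$ span $V_0$, so the vector is fixed by $N^-$.

We let $\tG$ act on maps $\omega$ defined on $V$ by $(a.\omega)(v)=\omega(v+a)$ and $(g.\omega)(v)=\omega(g^{-1}v)$.

\subsection{Uniformity seminorms}

Let $V$ act on a standard probability space $(\Omega,\mu)$, preserving $\mu$. Functions on $\Omega$ are real-valued and bounded. We write $T_vf(\omega)=f(v.\omega)$ and
\[
I_f(F)=\int\prod_{v\in F}T_vf\,d\mu .
\]
For a subspace $U\leq V$ with F\o lner sequence $(\Phi_n)$, the Host--Kra seminorms are given by
\[
\|f\|_{U,s}^{2^s}=\lim_{n\to\infty}\bE_{h\in\Phi_n^s}\int\prod_{\epsilon\in\{0,1\}^s}T_{\epsilon\cdot h}f\,d\mu .
\]
They do not depend on $(\Phi_n)$. We use the following facts, for which we refer to \cite{HK}, \cite[Appendix A]{BTZ} and \cite{TZ}. The last one is the concatenation theorem of Tao and Ziegler.
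\begin{itemize}
\item[(Z1)] There are $\sigma$-algebras $\cZ_{U,1}\subset\cZ_{U,2}\subset\cdots$ such that $\|f\|_{U,s}=0$ if and only if $\bE(f\mid\cZ_{U,s})=0$. They are preserved by every automorphism of $(\Omega,\mu)$ which normalizes the action of $U$.
\item[(Z2)] If $f$ is measurable for a $U$-invariant $\sigma$-algebra, then so is $\bE(f\mid\cZ_{U,s})$.
\item[(Z3)] If $U$ is a line, $S\subset U$ is finite and non-empty, and $\|f\|_{U,|S|}=0$, then the F\o lner averages of $I_f(tS)$ over $t\in\bQ$ tend to zero.
\item[(Z4)] $\cZ_{U,s}\cap\cZ_{U',s'}\subset\cZ_{U+U',s+s'}$.
\end{itemize}
We write $\cZ_U=\bigvee_s\cZ_{U,s}$, and we say that $f$ is \textbf{$U$-uniform} if $\bE(f\mid\cZ_U)=0$.

\subsection{Nil-solenoids}

Let $\bA$ be the ring of adeles of $\bQ$, and let $\fl$ be a finite-dimensional nilpotent Lie algebra over $\bQ$. For a commutative $\bQ$-algebra $R$, we write $L(R)$ for $\fl_R=\fl\otimes R$ with the Baker--Campbell--Hausdorff product. The compact space
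\[
X_\fl=L(\bA)/L(\bQ)
\]
is called a \textbf{nil-solenoid}, and its base point is denoted by $o$. By strong approximation, it is the inverse limit of the nilmanifolds $L(\bR)/\Gamma$ over the lattices $\Gamma\subset L(\bQ)$. By Malcev's theory, every nilmanifold of a connected and simply connected group occurs in such a limit.

Fix a non-trivial character $\xi$ of $\bA/\bQ$. If $\fl$ is abelian, then $X_\fl=\fl\otimes(\bA/\bQ)$ is a compact group, whose characters are the maps $\xi\circ\chi$ with $\chi\in\fl^*$. Van der Corput's lemma gives the following form of Weyl's theorem: along any F\o lner sequence in $\bQ^m$,
\begin{equation}\label{Weyl}
\bE_{s\in\Phi_n}\xi(p(s))\to0\quad\text{for every non-constant polynomial $p:\bQ^m\to\bA/\bQ$}.
\end{equation}

Let $\fm$ be a rational nilpotent Lie algebra with lower central series $\fm=\fm^{(1)}\supset\fm^{(2)}\supset\cdots$, and let $U\leq V$ be a subspace. The polynomial maps in
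\[
\fl=\sum_{j\geq1}\fm^{(j)}\otimes\bQ[U]_{\deg\leq j}
\]
form a Lie algebra under the pointwise bracket. We write $\cP(U,\fm)=X_\fl$. Evaluation at $v\in U$ induces a map $\ev_v:\cP(U,\fm)\to X_\fm$. The translations and linear automorphisms of $U$ act on $\cP(U,\fm)$, and $\ev_0(v.x)=\ev_v(x)$.

\section{Removing the dilation: Proof of Theorem \ref{Thm_main} for separated sets}\label{Sec:Main}

\subsection{Three ingredients}

We call a finite set $F\subset V$ \textbf{separated} if $\langle\cdot,e_+\rangle$ is injective on $F$ and, in the case $d=2$, the same holds for $\langle\cdot,e_-\rangle$.

\begin{theorem}\label{Thm_control}
Let $H$ act on $(\Omega,\mu)$, let $f$ be a $P$-invariant function, and let $F$ be separated. Then $I_f(F)=I_{\bE(f\mid\cZ_V)}(F)$.
\end{theorem}

\begin{theorem}\label{Thm_approx}
Let $U\leq V$ be a subspace, let $f:\Omega\to[-1,1]$ be $\cZ_U$-measurable, and let $\eps>0$. There exist $\fm$, a continuous function $\Psi:X_\fm\to[-1,1]$, and a $U$-invariant probability measure $\lambda$ on $\Omega\times\cP(U,\fm)$ with first marginal $\mu$, such that
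\[
\int|f(\omega)-\Psi(\ev_0x)|\,d\lambda(\omega,x)\leq\eps .
\]
\end{theorem}

We call a probability measure on $\cP(V,\fm)$ \textbf{scale-free} if it is $\tG$-invariant and, for every finite subset $F$ of a level set of $Q$, the law of $(\ev_{rv})_{v\in F}$ is the same for all $r\in\bQ^*$.

\begin{theorem}\label{Thm_scalefree}
Let $\nu$ be a $V$-invariant and $V$-ergodic probability measure on $\cP(V,\fm)$. Then the closed convex hull of $G\nu$ contains a scale-free measure.
\end{theorem}

\begin{remark}
These theorems are proved in Section \ref{Sec:Control}, Appendix \ref{App} and Section \ref{Sec:Rigidity} respectively.
\end{remark}

\subsection{Proof of Theorem \ref{Thm_main} assuming Theorems \ref{Thm_control}--\ref{Thm_scalefree}}\label{subsec:mainproof}

Let $F$ be spherical, with $k$ elements. After a translation, $F\subset\{Q=c\}$. If $d\geq3$, then the rational null vectors are Zariski dense in the null cone, which is irreducible and spans $V$. We can therefore choose $e_+$ so that $F$ is separated. If $d=2$ and $c\neq0$, then $F$ is automatically separated.

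Let $\Omega\subset\{0,1\}^V$ be the compact $\tG$-space of all sets which contain no copy of $F$, and let $f(\omega)=\omega(0)$. Let $\delta$ be the maximum of $\int f\,d\mu$ over all $V$-invariant probability measures $\mu$ on $\Omega$. By the correspondence principle, it suffices to show that $\delta=0$. We do this now for separated $F$, which leaves only the case $d=2$, $c=0$.

By a \textbf{model} we mean a space $X=\cP(V,\fm)$, a function $\psi=\Psi\circ\ev_0$ with $\Psi:X_\fm\to[0,1]$ continuous, and a $V$-invariant probability measure $\lambda$ on $\Omega\times X$ with $\int f\,d\lambda=\delta$. Its \textbf{error} is $\int(f-\psi)^2\,d\lambda$. Let $\eta$ be the infimum of all errors. Fix $\eps>0$ and a model with error less than $\eta+\eps^2$.

Since $\delta$ is maximal, almost every $V$-ergodic component of $\lambda$ is again a model, so we may assume that $\lambda$ is $V$-ergodic. The functions $f$ and $\psi$ are continuous and $G$-invariant. Hence every measure in the closed convex hull of $G\lambda$ is a model with the same error. By Theorem \ref{Thm_scalefree} and compactness, one of them has a scale-free marginal on $X$. Averaging it over the amenable group $H$ does not change this marginal. We may thus assume that $\lambda$ is $H$-invariant and that
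\[
I_\psi(rF)=I_\psi(F)\quad\text{for all $r\in\bQ^*$}.
\]

Let $g=\bE(f-\psi\mid\cZ_V)$, computed in $(\Omega\times X,\lambda)$. By Theorem \ref{Thm_approx}, we can couple this system with some $\cP(V,\fm')$ so that $g$ is as close as we like in $L^2$ to a function $\psi'=\Psi'\circ\ev_0$. Truncating $\psi+\psi'$ to $[0,1]$ gives a model based on $\fm\times\fm'$. It follows that
\[
\eta\leq\|f-\psi-g\|_2^2=\|f-\psi\|_2^2-\|g\|_2^2,
\]
and so $\|g\|_2<\eps$. Applying Theorem \ref{Thm_control} to both $f$ and $\psi$, we get $|I_f(rF)-I_\psi(rF)|\leq k\eps$ for all $r\in\bQ^*$. Since $I_f(F)=0$, we conclude that $I_f(rF)\leq2k\eps$ for all $r\in\bQ^*$.

Now let $\eps\to0$ and take a weak limit of the marginals on $\Omega$. We obtain a $V$-invariant measure for which $f$ has mean $\delta$ and $I_f(rF)=0$ for every $r\in\bN$. The multiple recurrence theorem \cite{FK}, applied to the commuting transformations $T_v$ with $v\in F$, forces $\delta=0$. \qed

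\section{Elimination by counting: Proof of Theorem \ref{Thm_control}}\label{Sec:Control}

We deduce the theorem from a planar statement. Let $\bQ^2\rtimes\bQ^*$ act on $(\Omega,\mu)$, where $t\in\bQ^*$ is the boost $(u,w)\mapsto(tu,w/t)$, and let $U_1=\bQ\times\{0\}$. If $f_0,\dots,f_k$ are boost-invariant, then
\begin{equation}\label{boost}
\int\prod_iT_{(tu_i,w_i/t)}f_i\,d\mu\quad\text{does not depend on $t\in\bQ^*$}.
\end{equation}

\begin{lemma}\label{Lemma_planar}
Let $f_0,\dots,f_k$ be boost-invariant, suppose that $f_0$ is $U_1$-uniform, and let $v_i=(u_i,w_i)$ be distinct points. Then $\int\prod_iT_{v_i}f_i\,d\mu=0$ in each of the following cases:
\begin{itemize}
\item[$(a)$] The numbers $u_0,\dots,u_k$ are distinct.
\item[$(b)$] Every $v_i$ lies on a coordinate axis, and $u_0\neq0$.
\end{itemize}
\end{lemma}

\subsection{Proof of Theorem \ref{Thm_control} assuming Lemma \ref{Lemma_planar}}

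Let $F=\{v_0,\dots,v_k\}$, in any order, and let $f_0,\dots,f_k$ be $P$-invariant. Since $\bE(f\mid\cZ_V)$ is $P$-invariant, it suffices by telescoping to show that $\int\prod_iT_{v_i}f_i\,d\mu=0$ whenever $f_0$ is $V$-uniform. We may assume that $v_0=0$. Let $D$ be the projection of $\prod_{i\geq1}T_{v_i}f_i$ onto the $P$-invariant functions. The integral equals $\int f_0D\,d\mu$, so we need to show that $D$ is $\cZ_V$-measurable.

Consider a line $\ell=\bQ\,n_ae_-$. The group $A'=n_aAn_a^{-1}\leq P$ acts by boosts on the plane $\ell+\bQ e_+$ and fixes its orthogonal complement. The function $D'=D-\bE(D\mid\cZ_\ell)$ is $A'$-invariant and $\ell$-uniform. For $p\in P$, the $\ell$-coordinates $2\langle pv_i,e_+\rangle$ of the points $pv_i$ are distinct. Their components in the orthogonal complement can be absorbed into the functions $f_i$, which remain $A'$-invariant. Lemma \ref{Lemma_planar}$(a)$ thus gives
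\[
\int D'\prod_{i\geq1}T_{pv_i}f_i\,d\mu=0\quad\text{for all $p\in P$}.
\]
Since $D$ lies in the closed convex hull of these products, $\int D'D\,d\mu=0$. Hence $D$ is $\cZ_\ell$-measurable.

If $d\geq3$, the lines $\bQ\,n_ae_-$ span $V$. If $d=2$, the same argument applies to $\ell=\bQ e_+$. In both cases $D$ is $\cZ_{\ell_j}$-measurable for lines $\ell_1,\dots,\ell_d$ which span $V$. Writing $\Pi_{j,s}=\bE(\,\cdot\mid\cZ_{\ell_j,s})$, we have $D=\lim_s\Pi_{1,s}\cdots\Pi_{d,s}D$. By (Z2) and (Z4), each term of this sequence is $\cZ_V$-measurable. \qed

\subsection{Lines and points in a grid}

The next lemma turns many correlations between $f$ and other functions into a correlation of $f$ with itself. The count is in the spirit of the bound of Katz and Trevisan \cite{KT} for locally decodable codes, and the exponential moment estimate is that of Azuma \cite{Az}.

\begin{lemma}\label{Lemma_count}
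For all $k\geq1$ and $\delta>0$ there are $J\in\bN$ and $\delta'>0$ with the following property. Let $f,g_1,\dots,g_k:\Omega\to[-1,1]$ and $y_{j,i}\in\bQ^2$ satisfy
\[
\Big|\int f\prod_{i=1}^kT_{y_{j,i}}g_i\,d\mu\Big|\geq\delta\quad\text{for $j=1,\dots,J$}.
\]
Put $y_{j,0}=0$, and $y(\alpha)=\sum_jy_{j,\alpha_j}$ for a word $\alpha\in\{0,\dots,k\}^J$. Then there is a non-empty set $S$ of words such that
\[
\Big|\int\prod_{\alpha\in S}T_{y(\alpha)}f\,d\mu\Big|\geq\delta'.
\]
\end{lemma}

\begin{proof}
Let $\gamma=\delta/2$. After rounding, we may assume that each $g_i$ takes at most $q=q(k,\delta)$ values and that the $j$th integral, multiplied by a sign $\sigma_j$, is at least $\gamma$.

Let $W$ be the set of words with exactly one zero, and let $n=|W|=Jk^{J-1}$. If $\alpha\in W$ has its zero in position $j$, let $\alpha^i$ be the word obtained by changing this zero to $i$, and put
\[
X_\alpha=T_{y(\alpha)}f,\qquad Y_\alpha=\sigma_j\prod_{i=1}^kT_{y(\alpha^i)}g_i.
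\]
Since $y(\alpha^i)=y(\alpha)+y_{j,i}$, we have $\int X_\alpha Y_\alpha\,d\mu\geq\gamma$.

There are only $k^J$ words without a zero. Hence the vector $(Y_\alpha)_{\alpha\in W}$ takes its values in a set $\mathcal{Y}\subset[-1,1]^W$ with at most $q^{k^{J+1}}$ elements. By Jensen's inequality, and since $\exp(\gamma x)\leq\cosh\gamma+x\sinh\gamma$ for $|x|\leq1$,
\[
\exp(\gamma^2n)\leq\int\exp\Big(\gamma\sum_{\alpha\in W} X_\alpha Y_\alpha\Big)d\mu
\leq\sum_{b\in\mathcal{Y}}\int\prod_{\alpha\in W}(\cosh\gamma+b_\alpha X_\alpha\sinh\gamma)\,d\mu .
\]
Set $\delta'=\exp(-\gamma n)$ and suppose that the conclusion fails. Expanding the product, we see that each integral on the right is at most
\[
(\cosh\gamma)^n+\delta'\exp(\gamma n)\leq2\exp(\gamma^2n/2).
\]
Thus $\gamma^2Jk^{J-1}/2\leq\log2+k^{J+1}\log q$. This is false once $J>2\gamma^{-2}(1+k^2\log q)$.
\end{proof}

\begin{lemma}\label{Lemma_row}
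Let $f$ be boost-invariant and $U_1$-uniform, and let $g_1,\dots,g_k$ be arbitrary, where $k\geq0$. Let $r_0,\dots,r_k\in\bQ(z)$ be distinct rational functions which vanish at infinity, and let $b_0,\dots,b_k\in\bQ$. Then
\[
\int T_{(r_0(z),b_0)}f\,\prod_{i=1}^kT_{(r_i(z),b_i)}g_i\,d\mu\to0\quad\text{as $z\to\infty$ in $\bN$}.
\]
\end{lemma}

\begin{proof}
By \eqref{boost} and (Z3),
\begin{equation}\label{rowzero}
I_f(S)=0\quad\text{for every non-empty finite set $S\subset U_1$}.
\end{equation}
This settles the case $k=0$. In general we may assume that all functions are bounded by $1$ and, after translating and replacing the $g_i$ by vertical translates, that $r_0=0$ and that all $b_i$ vanish.

Suppose that the integral has absolute value at least $\delta$ for infinitely many $z$. We choose $z_1,\dots,z_J$ among these so that the sums $\sum_jr_{\alpha_j}(z_j)$ are distinct for distinct words $\alpha$. This can be done one step at a time: for large $z_j$, the numbers $r_i(z_j)$ are distinct and much smaller than the gaps between the earlier partial sums. Lemma \ref{Lemma_count}, with $y_{j,i}=(r_i(z_j),0)$, now contradicts \eqref{rowzero}.
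\end{proof}

\subsection{Proof of Lemma \ref{Lemma_planar}}

We may assume that $|f_i|\leq1$ and, by \eqref{rowzero}, that $k\geq1$. Denote the integral by $I$, and suppose that $I\neq0$.

\medskip
\noindent\textbf{Case $(a)$.} Translate so that $v_0=0$. For $z\in\bN$, put
\[
g_i=T_{(0,w_iz)}f_i\quad\text{and}\quad y_{j,i}=\Big(\frac{u_i}{z+j},\,w_ij\Big).
\]
By \eqref{boost}, we have $\int f_0\prod_{i\geq1}T_{y_{j,i}}g_i\,d\mu=I$ for all $j$. Apply Lemma \ref{Lemma_count}. Since $J$ and $\delta'$ do not depend on $z$, a single set $S$ of words satisfies its conclusion for infinitely many $z$. We have
\[
y(\alpha)=\Big(\sum_j\frac{u_{\alpha_j}}{z+j},\ \sum_jw_{\alpha_j}j\Big).
\]
The first coordinates are distinct rational functions of $z$, as one sees from their residues, and the second coordinates do not involve $z$. This contradicts Lemma \ref{Lemma_row}.

\medskip
\noindent\textbf{Case $(b)$.} Let $(0,b_1),\dots,(0,b_m)$ be the points on the vertical axis, and let $g_1,\dots,g_m$ be their functions. By $(a)$, we may assume that $m\geq1$. Put $W_z=\prod_{u_i\neq0}T_{(u_i/z,0)}f_i$. For $n\in\{1,\dots,M\}^m$, write $|n|=\sum_jn_j$. By \eqref{boost} and a vertical translation,
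\[
I=\int\bE_n\,T_{(0,-b\cdot n)}W_{z+|n|}\,\prod_{j=1}^mT_{(0,\,b_j(z+|n|)-b\cdot n)}g_j\,d\mu\quad\text{for all $z\in\bN$}.
\]
The $j$th factor in the product does not depend on $n_j$. Applying the Cauchy--Schwarz inequality once in each variable, we get
\[
I^{2^m}\leq\bE_{n^0,n^1}\int\prod_{\epsilon\in\{0,1\}^m}T_{(0,-b\cdot n^\epsilon)}W_{z+|n^\epsilon|}\,d\mu,\qquad n^\epsilon=(n_1^{\epsilon_1},\dots,n_m^{\epsilon_m}).
\]
The proportion of pairs $(n^0,n^1)$ for which two of the numbers $|n^\epsilon|$ coincide is at most $4^m/M$. Fix $M$ large. Then there is a pair for which the numbers $|n^\epsilon|$ are distinct and the last integral is at least $I^{2^m}/2$ for infinitely many $z$. The horizontal shifts $u_i/(z+|n^\epsilon|)$ are distinct rational functions, so we again contradict Lemma \ref{Lemma_row}. \qed

\section{Rigidity on nil-solenoids: Proof of Theorem \ref{Thm_scalefree}}\label{Sec:Rigidity}

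We argue by induction on the dimension, which requires a larger class of actions.

\begin{definition}
An action of $H$ or $\tG$ on $X=X_\fl$ by homeomorphisms is \textbf{affine} if there is a representation $\theta$ of the group by $\bA$-linear automorphisms of the Lie algebra $\fl_\bA$ such that:
\begin{itemize}
\item $h.(gx)=\theta_h(g)(h.x)$ for all $g\in L(\bA)$ and $x\in X$.
\item $\theta_h$ is unipotent for $h\in H_u$.
\item The boosts fix $o$, and there is a grading $\fl=\bigoplus_{n\in\bZ}\fl_n$ by \textbf{weights} such that $\theta_{\beta_t}=t^n$ on $\fl_n$.
\end{itemize}
For $\tG$ we also require that $G$ fixes $o$ and that $\theta|_G$ comes from an algebraic representation of $\SO(Q)$ on $\fl$.
\end{definition}

\begin{definition}
For an affine $\tG$-action, a probability measure is \textbf{round} if it is the $K$-invariant measure on a $\tG$-invariant orbit $Kmo$, where $m\in\fl^G\otimes\bA$ and where $K\leq L(\bA)$ is the group given by a closed $\theta$-invariant $\bA$-subalgebra $\fk\subset\fl_\bA$.
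\end{definition}

Round measures are $\tG$-invariant, because an orbit carries at most one invariant probability measure. The action of $\tG$ on $\cP(V,\fm)$ is affine.

\begin{theorem}\label{Thm_round}
Consider an affine action of $\tG$ on $X$ and a probability measure $\nu$ on $X$.
\begin{itemize}
\item[$(a)$] If $d=2$ and $\nu$ is $\tG$-invariant and $\tG$-ergodic, then $\nu$ is round.
\item[$(b)$] If $d\geq3$ and $\nu$ is $V$-invariant and $V$-ergodic, then the closed convex hull of $G\nu$ contains a round measure.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{Thm_scalefree} assuming Theorem \ref{Thm_round}}

If $d=2$, the closed convex hull of $G\nu$ contains an invariant measure by amenability, and this is a mixture of round measures. In all dimensions it therefore suffices to show that a round measure on $\cP(V,\fm)$ is scale-free. Let $K$, $\fk$ and $x=mo$ be its data. Let $F$ be a finite subset of $\{Q=c\}$, and write $E_r=(\ev_{rv})_{v\in F}$.

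We first show that $E_r(\fk)$ does not depend on $r$. Recall that $\bQ[V]=\bigoplus_{j\geq0}\bQ[Q]\,\mathcal{H}_j$, where $\mathcal{H}_j$ is the space of homogeneous polynomials of degree $j$ killed by the Laplacian $\Delta$ of $Q$. The Casimir operator acts on the $j$th summand by $j(j+d-2)$, and these numbers are distinct. The rational span of $\theta(G)$ contains this operator, by Zariski density. Hence $\fk=\bigoplus_j\fk^j$, where $\fk^j$ consists of those elements of $\fk$ which have the form
\[
p=\sum_{i\geq0}Q^ih_i,\qquad h_i\in\fm_\bA\otimes\mathcal{H}_j .
\]
Let $\fa_j$ be the $\bQ$-vector space of all terms $h_0$ which occur here.

Since $\fk$ is translation-invariant, it is stable under partial derivatives, and so $\fk^j$ is stable under $\Delta$. For $h\in\mathcal{H}_j$ and $i\geq1$ we have $\Delta(Q^ih)=\kappa_iQ^{i-1}h$, where $\kappa_i=2i(2i+2j+d-2)\neq0$. For $b\in\bQ$, the operator
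\[
\sum_{i\geq0}\frac{b^i}{\kappa_1\cdots\kappa_i}\,\Delta^i
\]
is unipotent, and thus bijective on $\fk^j$. It sends $p$ to a polynomial whose harmonic term is $\sum_ib^ih_i$, and this term agrees with $p$ on $\{Q=b\}$. Therefore $\fk^j$ and $\fa_j$ have the same restrictions to $\{Q=b\}$. Taking $b=r^2c$ and using homogeneity, we get
\[
E_r(\fk)=\sum_jE_r(\fa_j)=\sum_jE_1(\fa_j).
\]
So the group $K'=E_r(K)$ does not depend on $r$, and it contains the diagonal copy of $\ev_0(K)$, since $\fa_0=\ev_0(\fk)$.

Next, $m$ is a polynomial in $Q$, so all coordinates of $E_r(x)$ are equal. As $Kx$ is translation-invariant, their common value $\ev_0((rv).x)$ lies in $\ev_0(K)\ev_0(x)$. It follows that
\[
E_r(Kx)=K'\cdot(\ev_0x,\dots,\ev_0x)\quad\text{for all $r\in\bQ^*$}.
\]
The law of $E_r$ is the unique $K'$-invariant probability measure on this orbit. \qed

\subsection{Two lemmas}

We begin with some remarks on affine actions. If $h.o=ao$, then $\Ad(a)^{-1}\theta_h$ preserves $L(\bQ)$. Hence $\theta$ is rational on the centre $\fz$ of $\fl$ and on $\fl^{\ab}=\fl/[\fl,\fl]$. We write $X^{\ab}=X_{\fl^{\ab}}$. A rational functional $\chi$ on $\fl^{\ab}$ defines a map $\chi:X\to\bA/\bQ$, and $\chi(h.x)=(\chi\theta_h)(x)+\chi(h.o)$. We note that
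\begin{equation}\label{fixedchi}
\text{if $\chi\theta_h=\chi$ for all $h$, then $\chi(h.x)=\chi(x)$ for all $h$ and $x$}.
\end{equation}
Indeed, $h\mapsto\chi(h.o)$ is then a homomorphism. It vanishes on $A$, hence on $H$, and for a $\tG$-action it also vanishes on $G$.

By a \textbf{fibre} we mean a fibre of $X\to X_{\fl/\fl'}$, where $\fl'$ is a rational subspace with $[\fl,\fl]\subset\fl'\subsetneq\fl$.

\begin{lemma}\label{Lemma_descent}
For an affine $\tG$-action, suppose that a fibre $X'$ is preserved by $V$ and by a Zariski dense subgroup of $G$. Then $X'$ is $\tG$-invariant, and it can be identified with $X_{\fl'}$ so that the action is affine and round measures on $X_{\fl'}$ become round measures on $X$.
\end{lemma}

\begin{proof}
The fibre determines $\fl'$, so $\fl'_\bA$ is $\theta$-invariant by Zariski density. The image of $X'$ in $(\fl/\fl')\otimes(\bA/\bQ)$ is a point fixed by a Zariski dense subgroup, so it lies in $(\fl/\fl')^G\otimes(\bA/\bQ)$. By complete reducibility, it is the image of some $m\in\fl^G\otimes\bA$. Thus $X'=mL'(\bA)o$. We identify $X_{\fl'}$ with $X'$ by $x\mapsto mx$. The new representation is $\Ad(m)^{-1}\theta\Ad(m)$, which agrees with $\theta$ on $G$, and an orbit $Km'o$ corresponds to $(mKm^{-1})mm'o$.
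\end{proof}

The second lemma is a version, for invariant measures, of the classical principle that dynamics on a nilmanifold is governed by the abelianization \cite{Par}. It is proved in Subsection \ref{subsec:lift}.

\begin{lemma}\label{Lemma_lift}
For an affine $H$-action, let $\nu$ be an ergodic invariant probability measure on $X$ whose image in $X^{\ab}$ is the Haar measure. Then $\nu$ is the Haar measure on $X$.
\end{lemma}

\subsection{Proof of Theorem \ref{Thm_round} assuming Lemma \ref{Lemma_lift}}

We use induction on $\dim\fl$. Note that the Haar measure on $X$ is round. Below, $\chi$ ranges over the non-zero rational functionals on $\fl^{\ab}$, and $\widehat\nu(\chi)=\int\xi\circ\chi\,d\nu$.

\medskip
\noindent\textbf{Part $(a)$.} We use the following case of a theorem of Bj\"orklund and Fish \cite[Theorem 1.19]{BF}. Suppose that $\bQ^*$ acts on a finite-dimensional rational vector space $W=\bigoplus_{n\neq0}W_n$, by $t^n$ on $W_n$. Then every ergodic invariant probability measure on the Pontryagin dual of $W$ is the Haar measure on the annihilator of a graded subspace.

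Suppose first that every fibre is $\nu$-null. Write $X^{\ab}$ as the product of its part of weight zero and its part of non-zero weights. There are only countably many rational subspaces. Hence, by the quoted theorem, almost every $A$-ergodic component of the image of $\nu$ is the product of a point mass and the full Haar measure. So $\widehat\nu(\chi)=0$ unless $\chi$ is fixed by $A$.

Since $|\widehat\nu|$ is constant on $H$-orbits, any $\chi$ with $\widehat\nu(\chi)\neq0$ is fixed by all conjugates of $A$, and thus by $H$. By \eqref{fixedchi} and ergodicity, it is then almost surely constant, contrary to our assumption. Therefore $\nu$ projects to the Haar measure on $X^{\ab}$, and Lemma \ref{Lemma_lift} applies.

Otherwise, choose a fibre of positive measure with $\dim\fl'$ minimal. Two distinct $H$-translates of it meet in a null set, so its stabilizer has finite index in $H$. The stabilizer thus contains $V$ and a subgroup of finite index in $A$. By Lemma \ref{Lemma_descent} the fibre is invariant, hence conull, and we conclude by induction.

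\medskip
\noindent\textbf{Part $(b)$.} Let $\tG^+=V\rtimes G^+$, and let $Y_\chi$ be the closed $\tG^+$-invariant set of all $x$ for which $h\mapsto\chi(h.x)$ is constant on $\tG^+$. If $\nu(Y_\chi)>0$ for some $\chi$, then by ergodicity $\nu$ is concentrated on a set of the form
\[
\{x\in X\mid\chi(h.x)=a\text{ for all }h\in\tG^+\}.
\]
This is a $\tG^+$-invariant fibre, so we conclude by Lemma \ref{Lemma_descent} and induction.

Suppose now that all $Y_\chi$ are null. Let $u_1,u_2,\dots$ run periodically through the coordinate one-parameter subgroups of $V$, $N$ and $N^-$. The images of the maps $\gamma_m(s)=u_1(s_1)\cdots u_m(s_m)$ increase to $\tG^+$. Each $u_i$ acts on the $\bQ$-vector space $X^{\ab}$ by unipotent affine maps, so $s\mapsto\chi(\gamma_m(s).x)$ is a polynomial. Let $\nu_m$ be a limit point of the F\o lner averages of $\gamma_m(s)\nu$. By \eqref{Weyl} and dominated convergence,
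\[
|\widehat\nu_m(\chi)|\leq\nu\big(\{x\mid s\mapsto\chi(\gamma_m(s).x)\text{ is constant}\}\big)\to\nu(Y_\chi)=0\quad\text{as $m\to\infty$}.
\]
Hence some measure $\nu'$ in the closed convex hull of $G\nu$ projects to the Haar measure on $X^{\ab}$. By amenability, we can take $\nu'$ to be $H$-invariant.

The Haar measure on $X^{\ab}$ is $H$-ergodic. Indeed, otherwise some $\chi$ has a finite $H$-orbit. It is then fixed by $H$, and so by $\tG$, as noted in Subsection \ref{subsec:groups}. By \eqref{fixedchi} this gives $Y_\chi=X$, a contradiction. It follows that almost every ergodic component of $\nu'$ projects to the Haar measure on $X^{\ab}$. By Lemma \ref{Lemma_lift}, $\nu'$ is the Haar measure on $X$. \qed

\subsection{Proof of Lemma \ref{Lemma_lift}}\label{subsec:lift}

We use induction on $\dim\fl$, and assume that $\fl\neq0$. For every non-zero $H$-invariant rational subspace $\fw\subset\fz$, the image of $\nu$ in $X_{\fl/\fw}$ is then the Haar measure. Put
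\[
\fs=\{y\in\fl_\bR\mid\text{$\nu$ is invariant under the one-parameter group $\bR y\subset L(\bR)$}\}.
\]
It suffices to find a non-zero central element $y\in\fs$. Indeed, the closure of $\bR y$ in the compact group $X_\fz$ is $X_\fw$ for a non-zero rational subspace $\fw$. Replacing $\fw$ by the sum of its $H$-translates, we find that $\nu$ is $X_\fw$-invariant and projects to the Haar measure on $X/X_\fw$, so it is the Haar measure.

\medskip
\noindent\textbf{Step 1: Fourier coefficients along the centre.} The group $H_u$ acts unipotently on $\fz$, so it fixes a non-zero vector there, which we can take to be homogeneous of some weight $n$. The line spanned by this vector gives a free action of $Z\cong\bA/\bQ$ on $X$, and $\nu$ projects to the Haar measure on $X/Z$. For $q\in\bQ$, the measure $\int_Z\xi(qz)\,z\nu\,dz$ is thus dominated by the Haar measure on $X$. Let $\phi_q\in L^2(X)$ be its density.

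The functions $\phi_q$ determine $\nu$, and an element of $L(\bR)$ preserves $\nu$ if and only if it fixes all of them. Moreover, $H_u$ fixes each $\phi_q$, and $\beta_t\phi_{qt^n}=\phi_q$.

\medskip
\noindent\textbf{Step 2: Mautner's argument.} Let $R$ be an element of $H_u$ or of $\fs$. It fixes each $\phi_q$, and it acts on $L(\bR)$ by a unipotent automorphism $\vartheta$. If $\vartheta\neq1$, choose $y'$ such that $y=(\vartheta-1)y'$ is non-zero and fixed by $\vartheta$. For $s\in\bR$ we have $\vartheta^j(sy'/j)\to sy$ as $j\to\infty$, while
\[
\|\vartheta^j(sy'/j)\phi_q-\phi_q\|_2=\|(sy'/j)\phi_q-\phi_q\|_2\to0.
\]
Hence $y\in\fs$. If $R\in\fs$, then $y$ lies deeper than $R$ in the lower central series. By iteration, if $\fs\neq\{0\}$, then $\fs$ contains a non-zero central element, and we are done.

We may therefore assume that $\fs=\{0\}$. Then $\theta(H_u)$ is trivial on $\fl_\bR$, and hence on $\fl^{\ab}$. A non-zero functional of weight zero on $\fl^{\ab}$ would now, by \eqref{fixedchi}, give an invariant function on $X$ which is not almost surely constant. So the weight zero does not occur in $\fl^{\ab}$.

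\medskip
\noindent\textbf{Step 3: Weights of opposite signs.} Replacing $t$ by $1/t$ if necessary, we may assume that $n\geq0$. Let $y\in\fl_a\otimes\bR$ with $a<0$. We claim that $y\nu=\nu$. For every $q$,
\begin{equation}\label{contract}
\|y\phi_{qt^n}-\phi_{qt^n}\|_2=\|(t^ay)\phi_q-\phi_q\|_2\to0\quad\text{as $|t|\to\infty$}.
\end{equation}
If $n=0$, this proves the claim.

Let $n>0$, and let $\nu_b$ and $\nu_b'$ be the conditional measures of $\nu$ and $y\nu$ over $b\in X/Z$. By \eqref{Weyl}, every finite signed measure $\sigma$ on $Z$ satisfies Wiener's formula
\[
\lim_{j\to\infty}\bE_{t\in\Phi_j}|\widehat\sigma(qt^n)|^2=\sum_{z\in Z}\sigma(\{z\})^2\qquad(q\neq0).
\]
We choose the F\o lner sets $\Phi_j\subset\bQ$ so that $\min\Phi_j\to\infty$, apply the formula to $\nu_b$ and to $\nu_b-\nu_b'$, and integrate over $b$. Using $\|\phi_{qt^n}\|_2=\|\phi_q\|_2$ and \eqref{contract}, we get
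\[
\int\sum_z\nu_b(\{z\})^2\,db=\|\phi_q\|_2^2\quad(q\neq0),\qquad\int\sum_z(\nu_b-\nu_b')(\{z\})^2\,db=0.
\]
By ergodicity, the measures $\nu_b$ are either almost all non-atomic or almost all purely atomic. In the first case $\phi_q=0$ for all $q\neq0$, so $\nu$ is the Haar measure. In the second case $\nu_b'=\nu_b$ for almost every $b$. The claim follows.

\medskip
\noindent\textbf{Step 4: Positive weights.} Since $\fs=\{0\}$, no negative weight occurs in $\fl$. All weights of $\fl^{\ab}$ are thus positive, and hence so are all weights of $\fl$. The integer span of a sufficiently divisible multiple of a homogeneous basis is a lattice $\Gamma$, which $\beta_t$ maps into itself for $t\in\bN$. These lattices are cofinal, so it suffices to show that the image $\nu_\Gamma$ of $\nu$ in $L(\bR)/\Gamma$ is the Haar measure.

For $x\in L(\bR)/\Gamma$, the sequence $(\beta_tx)_{t\in\bN}$ is a polynomial orbit. By a theorem of Leibman \cite{Lei}, such an orbit is equidistributed as soon as its projection to the torus $L(\bR)/[L(\bR),L(\bR)]\Gamma$ is equidistributed. Since the weights are positive, Weyl's theorem shows that the latter holds for Haar almost every point of the torus, and thus for $\nu_\Gamma$-almost every $x$. As $\nu_\Gamma$ is invariant under each $\beta_t$, it is the Haar measure by dominated convergence. \qed

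\section{Independence of light rays: Proof of Theorem \ref{Thm_main} for planar cones}\label{Sec:Cones}

Let $V=\bQ^2$ and $Q(u,w)=uw$, and let $U_1$ and $U_2$ be the two coordinate axes. Let $H$ act on $(\Omega,\mu)$, and let $\cI$ be the $\sigma$-algebra of boost-invariant sets.

\begin{theorem}\label{Thm_cone}
Let $f:\Omega\to[0,1]$ be boost-invariant, let $F_i\subset U_i\setminus\{0\}$ be finite sets, and put $R_i=\prod_{v\in F_i}T_vf$. Then
\[
\bE(R_1R_2\mid\cI)=\bE(R_1\mid\cI)\,\bE(R_2\mid\cI).
\]
\end{theorem}

\subsection{Proof of Theorem \ref{Thm_main} assuming Theorem \ref{Thm_cone}}

After enlarging $F$, we may assume that $F=\{0\}\cup F_1\cup F_2$. Let $\Omega$, $f$ and $\delta$ be as in Subsection \ref{subsec:mainproof}, and suppose that $\delta>0$. By amenability, there is an $H$-invariant measure $\mu$ with $\int f\,d\mu=\delta$.

Consider the boost-invariant set $B=\{f=1\}\cap\{\bE(R_1\mid\cI)=0\}$. If $\mu(B)>0$, then by multiple recurrence $I_{1_B}(\{0\}\cup rF_1)>0$ for some $r\in\bN$. By \eqref{boost} this also holds for $r=1$, which contradicts $\int_BR_1\,d\mu=0$. So $\bE(R_1\mid\cI)>0$ almost everywhere on $\{f=1\}$, and the same is true for $R_2$. Theorem \ref{Thm_cone} now gives $I_f(F)=\int fR_1R_2\,d\mu>0$, contrary to the definition of $\Omega$. \qed

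\subsection{Proof of Theorem \ref{Thm_cone}}

We apply Lemma \ref{Lemma_planar}$(b)$ and its mirror image, with a boost-invariant test function placed at the origin. This shows that none of the three conditional expectations changes if we replace $f$ by $f_i=\bE(f\mid\cZ_{U_i})$ in the definition of $R_i$.

Given $\eps>0$, Theorem \ref{Thm_approx} provides a $U_i$-invariant coupling of $\Omega$ with a space $X_i=\cP(U_i,\fm_i)$ in which $f_i$ is within $\eps$ of $\Psi_i\circ\ev_0$ in $L^1$. The couplings with this property form a compact convex set which is preserved by the boosts, so we can choose a boost-invariant one. We join the two couplings relatively independently over $\Omega$. In the resulting extension, $R_i$ is within $|F_i|\eps$ in $L^1$ of a function on $X_i$ bounded by $1$. By the mean ergodic theorem, passing to an extension does not change conditional expectations on $\cI$. It therefore suffices to show that every boost-invariant ergodic probability measure $\nu$ on $X_1\times X_2$ is a product measure.

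We let $V$ act trivially on $X_1\times X_2$, which makes the action affine. By Theorem \ref{Thm_round}$(a)$, the measure $\nu$ is round. Its algebra $\fk$ is graded. The elements of weight zero are the constant polynomials, while negative weights occur only in the first factor and positive weights only in the second.

The map $(\ev_0,\ev_0)$ is invariant, so it is constant on the orbit which carries $\nu$. Hence $\fk_0$ stabilizes a point of $X_{\fm_1}\times X_{\fm_2}$, and is therefore countable. Being a submodule of a free $\bA$-module, it is zero. It follows that $K$ is a product of subgroups of the two factors, and so $\nu$ is a product measure. \qed

\appendix

\section{Polynomial models for structured functions: Proof of Theorem \ref{Thm_approx}}\label{App}

We use the familiar principle that a function which correlates with no Gowers-uniform function is close to a nilsequence; compare \cite{Fr}. By martingale convergence, we may assume that $f$ is $\cZ_{U,s}$-measurable for some $s\geq2$. Identify $U$ with $\bQ^r$. A \textbf{box} is a set $B=q^{-1}\{1,\dots,M\}^r$ with $q,M\in\bN$. For $g:B\to\bR$, extended by zero, let
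\[
\|g\|_B^{2^s}=|B|^{-s-1}\sum_{v,h_1,\dots,h_s\in U}\ \prod_{\epsilon\in\{0,1\}^s}g(v+\epsilon\cdot h).
\]
No constant below depends on the box.

\subsection{Dual functions}

For $\phi\in L^\infty(\Omega)$, let $\mathcal{D}\phi$ be a weak$^*$ limit point of the averages $\bE_{h\in\Phi_n^s}\prod_{\epsilon\neq0}T_{\epsilon\cdot h}\phi$. If $\int\phi\,\mathcal{D}\phi\,d\mu=0$, then $\|\phi\|_{U,s}=0$, and so $\int\phi f\,d\mu=0$. By the Hahn--Banach theorem, there is a finite linear combination $D$ of such functions with $\|f-D\|_1\leq\eps$. Write $D_\omega(v)=T_vD(\omega)$. We claim that there is a constant $C\geq\|D\|_\infty$ such that, for almost every $\omega$,
\begin{equation}\label{anti}
|\bE_{v\in B}\,g(v)D_\omega(v)|\leq C\|g\|_B\quad\text{for all boxes $B$ and all $g:B\to\bR$}.
\end{equation}

It suffices to consider $D=\mathcal{D}\phi$. The averages which define $T_v\mathcal{D}\phi$ change by $o(1)$, uniformly, if each $h_i$ is replaced by $h_i+h_i'$ with $v+h_i'\in B$. Average over all such $h'$. For fixed $h$ and $\omega$, we get a sum over cubes $(v+\epsilon\cdot h')_\epsilon$ which lie in a translate of a box of size $O_{r,s}(|B|)$, with $g$ at one vertex and bounded functions at the others. The Gowers--Cauchy--Schwarz inequality bounds the normalized sum by $C\|g\|_B$. This bound passes to the weak$^*$ limit for each $g$ in a countable dense set, and \eqref{anti} follows.

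\subsection{The inverse theorem}

The theorem of Green, Tao and Ziegler \cite{GTZ} states the following. If a function on an interval of integers is bounded by $1$ and has $U^s$-norm at least $\eta$, then it has correlation at least $c(s,\eta)>0$ with a sequence $n\mapsto\Psi(a^nx)$. Here $a$ is a translation on one of finitely many nilmanifolds of connected and simply connected groups, and $\Psi$ is bounded by $1$ and has bounded Lipschitz constant. The list and the bound depend only on $s$ and $\eta$.

By the Arzel\`a--Ascoli theorem, finitely many real functions $\Psi$ suffice, and we include their negatives. A finite list can be merged into one continuous function on one nilmanifold. To do so, take the product of the nilmanifolds with a circle, whose coordinate selects the function.

The linear map $\iota(v)=q\sum_i(2M)^{i-1}v_i$ is a Freiman isomorphism from $B$ onto a subset of an interval of length $O_r(|B|)$. We therefore obtain $\kappa>0$ and a single continuous function $\Psi$, with values in $[-1,1]$, such that every $g:B\to[-1,1]$ with $\|g\|_B\geq\eps/C$ has correlation at least $\kappa$ with a member of
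\[
\mathcal{F}=\{v\mapsto\Psi(a^{\iota(v)}x)\}.
\]
We may assume that $\mathcal{F}$ contains the zero function. Together with \eqref{anti}, this gives
\[
\bE_B\,gD_\omega\leq\eps+\frac{C}{\kappa}\sup_{\psi\in\mathcal{F}}\bE_B\,g\psi\quad\text{for all $g:B\to[-1,1]$}.
\]

By the minimax theorem, $D_\omega$ is within $2\eps$ in $L^1(B)$ of $C/\kappa$ times a convex combination of members of $\mathcal{F}$. By random sampling, we can replace the combination by an average of $\lceil(C/\kappa\eps)^2\rceil$ members, at the cost of a further $\eps$. We pass to the corresponding power of the nilmanifold and truncate to $[-1,1]$, which does not increase the distance to $f$. Let $\fm$ be the rational Lie algebra of this power, and let $\Psi$ now denote the truncated function, pulled back to $X_\fm$.

Maps of the form $v\mapsto a^{\iota(v)}x$ come from points of $\cP(U,\fm)$. Choosing these points from a countable dense set, we get, for every box $B$, a measurable map $x_B:\Omega\to\cP(U,\fm)$ such that
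\[
\int\bE_{v\in B}\,\big|T_vf(\omega)-\Psi(\ev_vx_B(\omega))\big|\,d\mu(\omega)\leq5\eps .
\]

\subsection{Passing to the limit}

Let $\lambda_B$ be the law of $(v.\omega,\,v.x_B(\omega))$, where $\omega$ has law $\mu$ and $v$ is uniform in $B$. The probability measures on $\Omega\times\cP(U,\fm)$ with first marginal $\mu$ form a compact set, on which the integral of $|f-\Psi\circ\ev_0|$ is continuous. Any limit point of $\lambda_B$ along a F\o lner sequence of boxes is $U$-invariant, and it satisfies the conclusion of the theorem with $5\eps$ in place of $\eps$. \qed

\end{document}
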